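# A classification of Rajchman self-affine measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which self-affine measures on $\mathbb R^d$ have a Fourier transform that vanishes at infinity. The linear parts are arbitrary invertible matrices, no separation is assumed, and contraction is needed only on average. An affinely irreducible system has at most $d$ maximal *Pisot factors*, and its stationary measure is Rajchman exactly when its image in each of them is absolutely continuous. For contracting systems we reduce this condition to finitely many equations for spectral radii of matrices with polynomial entries in the weights.

## 1. Introduction

Let $\Phi=\{f_i(x)=A_ix+b_i\}_{i=1}^m$, with $A_i\in GL_d(\mathbb R)$ and $b_i\in\mathbb R^d$. Let $p$ be a probability vector, always with positive entries, and let $\omega_1,\omega_2,\dots$ be independent with law $p$. We say that $(\Phi,p)$ *contracts on average* if almost surely
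$$\lim_{n\to\infty} \frac1n\log\|A_{\omega_1}\cdots A_{\omega_n}\|<0.$$
The *self-affine measure* $\mu=\mu_p$ is then the law of $X=\lim_n f_{\omega_1}\circ\cdots\circ f_{\omega_n}(0)$. It satisfies $\mu=\sum_i p_if_i\mu$.

For a probability measure $\nu$ put $\delta(\nu)=\limsup_{|\xi|\to\infty}|\widehat\nu(\xi)|$. The measure is *Rajchman* if $\delta(\nu)=0$.

We call $\Phi$ *affinely irreducible* if its maps preserve no common proper affine subspace. Otherwise $\mu$ lives on such a subspace and is not Rajchman.

### Previous results

Erdős [Er] and Salem [Sal] classified the Rajchman Bernoulli convolutions in terms of Pisot numbers. The strongest extensions cover four separate classes.

* **The line.** Li and Sahlsten [LS1] treated incommensurable ratios. Brémont [Br] gave the classification for orientation-preserving systems that contract on average. He showed that in the Pisot case the Rajchman property is equivalent to absolute continuity. For contractions, he confined the weights where this happens to finitely many analytic graphs. See also Varjú and Yu [VY].
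* **Similarities of $\mathbb R^d$.** Rapaport [Ra] characterized the contracting systems for which *some* $\mu_p$ is not Rajchman. He left open which $p$ have this property.
* **Proximal, strongly irreducible linear parts, $d\ge2$.** Li and Sahlsten [LS2] proved that every $\mu_p$ is Rajchman, for contractions without a common fixed point.
* **Equal linear parts.** Following Solomyak [So] and Fu, Wen and Zhu (see [FY]), Feng and Yi [FY] recently gave the classification when $A_1=\dots=A_m$. For integral systems of this kind, they also gave an algorithm that finds the Rajchman weights.

The general problem is discussed in [Sah, §4]. The results above leave out general diagonal and triangular systems, as well as non-conformal irreducible systems that are not proximal. We solve the general problem.

### Results

Call an integer $r\times r$ matrix $M$, $r\ge1$, *hyperbolic* if $\det M\ne0$ and no eigenvalue has modulus one. Write $\mathbb R^r=E^+\oplus E^-$ for its expanding and contracting subspaces, and $P_\pm$ for the projections. Since $|\det M|\ge1$, we have $E^+\neq0$. The eigenvalues on $E^+$ form a Pisot tuple in the sense of [Ra, FY].

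Let $\Gamma$ be the group generated by the $f_i$, and $G$ the group generated by the $A_i$.

**Definition.** A *Pisot factor* of $\Phi$ is a surjective affine map $\pi:\mathbb R^d\to E^+$, for some hyperbolic $M$, with the following property. There is a finite-index subgroup $\Gamma_0\le\Gamma$ such that every $\gamma\in\Gamma_0$ satisfies
$$\pi(\gamma x)=M^{-n(\gamma)}\pi(x)+P_+t(\gamma)\quad(x\in\mathbb R^d),\qquad\text{with } n(\gamma)\in\mathbb Z,\ t(\gamma)\in\mathbb Q^r.\tag{P}$$

**Theorem 1.** *Let $\Phi$ be affinely irreducible and let $(\Phi,p)$ contract on average. There are Pisot factors $\pi_1,\dots,\pi_h$, with $0\le h\le d$ and independent of $p$, such that every Pisot factor is an affine function of one of them. Moreover:*

*(a) $\delta(\mu)=\max_j\delta(\pi_j\mu)$, where an empty maximum is $0$.*

*(b) $\mu$ is Rajchman if and only if every $\pi_j\mu$ is absolutely continuous.*

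**Theorem 2.** *Let $\Phi$ be affinely irreducible, with all $A_i$ contractions in a common norm. Section 7 constructs from each $\pi_j$ an algebraic number $\Delta_j>1$ and a finite matrix $T_j(p)$ of integer polynomials, whose spectral radii satisfy*
$$\mu_p\text{ is Rajchman}\iff \operatorname{spr}T_j(p)=1/\Delta_j\quad(1\le j\le h).$$
*If $\Phi$ has no Pisot factor, every $\mu_p$ is Rajchman. If it has one, the Rajchman weights form a semialgebraic subset of a proper algebraic hypersurface in the simplex. This subset contains no $p$ with $p_1,\dots,p_{m-1}$ algebraically independent over $\mathbb Q$.*

In particular, Theorem 2 gives a finite criterion for the exceptional weights asked about in [Br, Remark 2.10] and [Ra, §1.2].

**Corollary 3.** *Suppose that $(\Phi,p)$ contracts on average and that the $f_i$ have no common fixed point. If $G$ is irreducible and not virtually abelian, then $\mu$ is Rajchman. This applies to every strongly irreducible $G$ when $d\ge3$.*

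This removes proximality from the qualitative theorem of [LS2].

**Corollary 4.** *In Theorem 1, let $A_i=\operatorname{diag}(a_{i,1},\dots,a_{i,d})$. Put two coordinates $k$ in the same block when their vectors $\chi_k=(\log|a_{i,k}|)_{i=1}^m$ are proportional. Then $\delta(\mu)=\max_J\delta(\mu_J)$, where $\mu_J$ is the marginal on the block $J$. In particular, if no two $\chi_k$ are proportional, then $\mu$ is Rajchman exactly when its $d$ coordinate marginals are.*

Our results are qualitative and give no rate of decay.

### The method

Our counting argument has a parallel in the multi-time renewal theory of Kordalis and Trevezas [KT]. They observe *one* path at *several horizons*, retain the terminal mark at each, and determine when two horizons share a mark.

Here the path is $A_{\omega_1}\cdots A_{\omega_n}$, and each frequency $\xi$ is a horizon. Its terminal mark is the time and place at which $\xi A_{\omega_1}\cdots A_{\omega_n}$ enters a fixed ball. We show that separated frequencies have separated marks, provided $|\widehat\mu|$ stays close to $\delta(\mu)>0$ along their paths. Frequencies of size at most $e^n$ have room for only $O(n)$ separated marks. This forces an orbit of linear growth, and hence a virtually cyclic action. The count replaces the renewal theorems of earlier proofs, which is why no hypothesis on $G$ is needed.

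A level-by-level chain of terminal marks, as in [KT], appears in Section 7. The non-proportionality in Corollary 4 is their condition of nondegenerate Gaussian contrasts. No theorem of [KT] is used.

The maximum principle in Section 5 and the torus argument in Section 6 extend ideas of Brémont. The use of square summability goes back to Pisot and Salem; compare [VY, Ra]. Related matrix criteria and overlap counts appear in [LNR, AFKP, FY].

## 2. Preliminaries

The hypotheses of Theorem 1 hold throughout Sections 2–7.

Frequencies are row vectors. Put $e(t)=e^{2\pi it}$ and $\varphi(\xi)=\widehat\mu(\xi)=\mathbb E\,e(\xi X)$. For a word $w=i_1\dots i_k$, write
$$f_w=f_{i_1}\circ\dots\circ f_{i_k},\qquad f_w(x)=A_wx+b_w,\qquad p_w=p_{i_1}\cdots p_{i_k}.$$
Write $\omega|k=\omega_1\dots\omega_k$. Fix $\kappa\in(0,1)$ with $\kappa|\xi|\le|\xi A_i|\le|\xi|/\kappa$ for all $\xi$ and $i$.

Stationarity gives
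$$\varphi(\xi)=\sum_{|w|=k}p_w\,e(\xi b_w)\varphi(\xi A_w).\tag{1}$$
So $|\varphi(\xi A_{\omega|k})|$ is a bounded submartingale. For every almost surely finite stopping time $\tau$,
$$|\varphi(\xi)|\le\mathbb E|\varphi(\xi A_{\omega|\tau})|.\tag{2}$$

There is a word $w_0$ such that $B=A_{w_0}$ has $\|B\|<1$. Move the origin to the fixed point of $f_{w_0}$, so that $f_{w_0}(x)=Bx$. This affects none of our statements.

**Lemma 5.** *(a) No finite-index subgroup of $\Gamma$ preserves a proper affine subspace.*

*(b) If $e(uX)$ is almost surely constant, then $u=0$.*

*Proof.* (a) Such a subspace has finitely many images under $\Gamma$. Each is preserved by a power of $f_{w_0}$, and so contains $0$. Their intersection contradicts affine irreducibility.

(b) Each $f_i$ maps $\operatorname{supp}\mu$ into itself. Hence the support contains $0$ and, by affine irreducibility, a basis $x_1,\dots,x_d$. By continuity $e(ux)=1$ on the support. The numbers $uB^nx_k$ are therefore integers tending to zero. Thus $uB^n=0$ for large $n$, and $u=0$. ∎

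For an affine map $\pi$, let $\dot\pi$ be its linear part. Let $W(\pi)$ be the space of row vectors that vanish on $\ker\dot\pi$. For surjective $\pi$,
$$\delta(\pi\mu)=\limsup_{\xi\in W(\pi),\ |\xi|\to\infty}|\varphi(\xi)|.\tag{3}$$

**Lemma 6.** *Let $\pi:\mathbb R^d\to E^+$ be a nonconstant affine map that satisfies (P) on a finite-index subgroup $\Gamma_0$. Then $n$ is a homomorphism, and $n(f_{w_0}^q)>0$ whenever $q\ge1$ and $f_{w_0}^q\in\Gamma_0$. Moreover $\dot\pi$, as a map onto its image, is a Pisot factor.*

*Proof.* The relation $\dot\pi\dot\gamma=M^{-n(\gamma)}\dot\pi$ determines $n(\gamma)$, so $n$ is a homomorphism. Let $n_0=n(f_{w_0}^q)$. Since $M^{-kn_0}\dot\pi=\dot\pi B^{qk}\to0$ as $k\to\infty$, we have $n_0>0$.

Evaluating (P) at $0$ gives
$$\pi(0)=P_+(I-M^{-n_0})^{-1}t(f_{w_0}^q)\in P_+\mathbb Q^r.$$
We may therefore replace $\pi$ by $\dot\pi$. Replacing $M$ by a positive power, we may also assume $n(\Gamma_0)=\mathbb Z$. The image of $\pi$ is then invariant under $M^{\pm1}$, and it contains each $P_+t(\gamma)=\pi(\gamma0)$.

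Let $Y$ be the real span of all $M^jt(\gamma)$ with $j\in\mathbb Z$ and $\gamma\in\Gamma_0$. Then $P_+Y\subset\pi(\mathbb R^d)$. The subspace $\pi^{-1}(P_+Y)$ is $\Gamma_0$-invariant, so $\pi(\mathbb R^d)=P_+Y$ by Lemma 5(a). Finally, $Y$ is a rational subspace. In a basis of the lattice $Y\cap\mathbb Z^r$, the restriction $M|_Y$ is a hyperbolic integer matrix with expanding subspace $P_+Y$. ∎

**Lemma 7.** *There are Pisot factors $\pi_1,\dots,\pi_h$, $h\le d$, such that every Pisot factor $\pi$ has $W(\pi)\subset W(\pi_j)$ for some $j$.*

*Proof.* Call two factors equivalent if their homomorphisms $n,n'$ are proportional on some common finite-index subgroup. By Lemma 6 we can then write $n=an''$ and $n'=a'n''$ there, with $a,a'$ positive integers and $n''$ integer valued.

The pair $(\pi,\pi')$ satisfies (P) for the matrix $M^a\oplus M'^{a'}$. Lemma 6 gives a factor in the same class whose space is $W(\pi)+W(\pi')$. So in each class, a space $W(\pi)$ of maximal dimension contains all the others.

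Now take finitely many inequivalent factors. A common finite-index subgroup acts commutatively on the sum of their spaces. On the complexification of $W(\pi)$, each joint eigenvalue $\chi$ of this action satisfies $\log|\chi|=cn$ for some $c<0$. Different factors thus share no joint eigenvalue. The decomposition into joint generalized eigenspaces shows that the sum is direct. Hence there are at most $d$ classes. ∎

## 3. Counting frequencies by their terminal marks

In Sections 3–5 we assume that $\delta:=\delta(\mu)>0$. Call a sequence $(\xi_n)$ *extremal* if $|\xi_n|\to\infty$ and $|\varphi(\xi_n)|\to\delta$.

**Lemma 8.**

*(a) If $|\xi|>T>0$, some word $w$ satisfies $\kappa T\le|\xi A_w|\le T$ and $|\varphi(\xi A_w)|\ge|\varphi(\xi)|$. Hence every annulus $\{\kappa T\le|\zeta|\le T\}$ contains a point where $|\varphi|\ge\delta$.*

*(b) If $(\xi_n)$ is extremal and $w$ is a word, then $e(\xi_nb_w)\varphi(\xi_nA_w)-\varphi(\xi_n)\to0$. In particular $(\xi_nA_w)$ is extremal.*

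*(c) If $(\xi_n)$ and $(\xi_n')$ are extremal and $\xi_n'-\xi_n\to u$, then $u=0$.*

*Proof.* (a) Apply (2) at the first time that $|\xi A_{\omega|k}|\le T$. The second statement follows by compactness.

(b) Put $z_{n,v}=e(\xi_nb_v)\varphi(\xi_nA_v)$ for $|v|=|w|$. By (1),
$$\sum_vp_v|z_{n,v}-\varphi(\xi_n)|^2=\sum_vp_v|z_{n,v}|^2-|\varphi(\xi_n)|^2.$$
The right side has upper limit at most $0$, by the definition of $\delta$.

(c) Pass to a subsequence with $\varphi(\xi_n)\to z$ and $\varphi(\xi_n')\to z'$, where $|z|=|z'|=\delta$. We have $|\varphi(\xi+v)-\varphi(\xi)|\le\varpi(v)$, where $\varpi(v)=\mathbb E|e(vX)-1|$ is continuous and vanishes at $0$. So (b) gives
$$|z'-e(ub_w)z|\le\varpi(uA_w)\quad\text{for every word }w.$$
Take $w=\omega|k$ and let $k\to\infty$. Then $e(uX)=z'/z$ almost surely, and Lemma 5(b) applies. ∎

A set is *1-separated* if distinct points are at distance at least one. The next proposition is the key step.

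**Proposition 9.** *There are $\varepsilon,C>0$ such that, for all integers $n\ge1$, every 1-separated subset of*
$$\mathcal E=\{\xi:|\varphi(\xi)|\ge\delta-\varepsilon\}$$
*has at most $Cn$ points of norm at most $e^n$.*

*Proof.* By Lemma 8(c) and compactness, there are $\varepsilon>0$ and $R_0\ge1$ such that no two points of
$$\mathcal E'=\{\xi:|\xi|\ge R_0,\ |\varphi(\xi)|\ge\delta-9\varepsilon\}$$
have their distance in $[1,1/\kappa]$. Choose $R\ge R_0/\kappa$ such that $|\varphi(\xi)|\le\delta+\varepsilon$ for $|\xi|\ge\kappa R$. By contraction on average, there is an integer $K$ with
$$\mathbb P(\|A_{\omega|Kn}\|\le e^{-n})\ge4/5\qquad(n\ge1).$$
Let $Q$ be the largest size of a 1-separated set in the closed ball of radius $R$. It suffices to bound a 1-separated set $F\subset\mathcal E\cap\{R<|\xi|\le e^n\}$.

For $\xi\in F$, let $\tau_\xi$ be the first $k$ with $|\xi A_{\omega|k}|\le R$. Let $\tau'_\xi$ be the first $k$ with $|\varphi(\xi A_{\omega|k})|<\delta-9\varepsilon$. The path has norm at least $\kappa R$ up to and including time $\tau_\xi$. So (2), applied at $\tau_\xi\wedge\tau_\xi'$, gives
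$$\delta-\varepsilon\le\delta+\varepsilon-10\varepsilon\,\mathbb P(\tau'_\xi\le\tau_\xi).$$
Thus $\mathbb P(\tau_\xi'\le\tau_\xi)\le1/5$. Call $\xi$ *good* for $\omega$ if $\tau_\xi\le Kn$ and $\tau_\xi<\tau'_\xi$. Each $\xi\in F$ is good with probability at least $3/5$.

Now fix one path $\omega$ and use it for all of $F$. Let $\xi\ne\xi'$ be good, with $\tau_\xi=\tau_{\xi'}=\tau$. Both $\xi A_{\omega|k}$ and $\xi'A_{\omega|k}$ lie in $\mathcal E'$ for $k\le\tau$. If their distance at such a time is at least $1$, then it exceeds $1/\kappa$, and so it is at least $1$ at the next time. By induction, the terminal positions are at distance at least $1$.

Hence at most $Q$ good points share a value of $\tau$, and at most $QKn$ points are good for $\omega$. Taking expectations gives $\frac35|F|\le QKn$. ∎

For $C>0$, define the set of frequencies whose orbits grow linearly:
$$Z(C)=\bigl\{\xi:\ \#\{\xi A_w:|w|\le k\}\le Ck\ \text{ for all }k\ge1\bigr\}.$$

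**Proposition 10.** *For some $C_1$, there is a linear subspace $U\subset Z(C_1)$ that contains an extremal sequence.*

*Proof.* Let $F$ be a maximal 1-separated subset of $\mathcal E$, and put $a_j=\#\{\xi\in F:e^j\le|\xi|<e^{j+1}\}$. Then $\sum_{0\le j<3n}a_j\le3Cn$. We claim that some integer $j_n\in[n,2n)$ satisfies
$$\sum_{|j-j_n|\le k}a_j\le10C(2k+1)\qquad(1\le k\le n).\tag{4}$$
Otherwise the integers in $[n,2n)$ are covered by integer intervals $J\subset[0,3n)$ with $\sum_{j\in J}a_j>10C|J|$. The Vitali covering lemma gives a disjoint subfamily of total size at least $n/3$. This contradicts the bound $3Cn$.

By Lemma 8(a), choose $\xi_n$ with $\kappa e^{j_n}\le|\xi_n|\le e^{j_n}$ and $|\varphi(\xi_n)|\ge\delta$. This sequence is extremal.

Fix $k\ge1$. For large $n$, all points $\xi_nA_w$ with $|w|\le k$ lie in $\mathcal E$, by Lemma 8(b). Each is therefore within distance $1$ of $F$. The logarithms of their norms differ from $j_n$ by at most $(k+1)\log(1/\kappa)$. By (4), for large $n$ these points are covered by at most $C_1k$ unit balls, where $C_1$ does not depend on $k$.

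Pass to a diagonal subsequence along which, for every pair of words, $\xi_n(A_v-A_w)$ either converges or tends to infinity. In the first case write $v\sim w$; the limit is then $0$, by Lemma 8(b),(c). This is an equivalence relation. By the covering bound, the words of length at most $k$ meet at most $C_1k$ classes. Hence
$$U=\{\xi:\xi A_v=\xi A_w\text{ whenever }v\sim w\}$$
is contained in $Z(C_1)$.

Finitely many of these linear equations define $U$, so $\operatorname{dist}(\xi_n,U)\to0$. Since $\varphi$ is uniformly continuous, the orthogonal projections of the $\xi_n$ to $U$ form an extremal sequence. ∎

## 4. From linear growth to a cyclic action

**Proposition 11.** *There are a subspace $W\supset U$ and $q\ge1$ such that $WB^q=W$ and the subgroup*
$$G_0=\{g\in G:\ g|_W=B^{qn}|_W\text{ for some }n\in\mathbb Z\}$$
*has finite index in $G$.*

*Proof.* Put $\ell=|w_0|$. We first find $C_2$ such that
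$$Z(C_1)A_w\subset Z(C_2)\quad\text{for every word }w.\tag{5}$$
Let $0\ne\xi\in Z(C_1)$, and let $O$ be the set of all $\xi A_w$. An orbit of the group $\langle B\rangle$ that meets $O$, say at $\xi A_v$, contains the distinct points $\xi A_vB^j$, $j\ge0$. It thus contributes at least $(k-|v|)/\ell$ points to $\{\xi A_w:|w|\le k\}$. Letting $k\to\infty$ shows that at most $C_1\ell$ such orbits meet $O$.

For $\zeta\in O$, the points $\zeta A_w$ with $|w|\le k$ lie in $O$ and have norms between $\kappa^k|\zeta|$ and $\kappa^{-k}|\zeta|$. Each $\langle B\rangle$-orbit has at most $1+2k\log\kappa/\log\|B\|$ points with such norms. This proves (5).

Call a finite union of linear subspaces an *arrangement*. Arrangements are algebraic sets, so they satisfy the descending chain condition and are closed under arbitrary intersections. For each $k$, the condition in the definition of $Z(C_2)$ describes an arrangement: take the union over all partitions of the words of length at most $k$ into at most $C_2k$ classes. Thus $Z(C_2)$ is an arrangement.

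Let $Y$ be the smallest arrangement that contains every $UA_w$. By (5), $Y\subset Z(C_2)$. The arrangement $YA_i^{-1}$ also contains every $UA_w$, so $YA_i\subset Y$. The descending chain $(YA_i^n)_n$ stabilizes, so $YA_i=Y$.

Therefore $G$ permutes the finitely many maximal subspaces of $Y$. One of them, $W$, contains $U$, and $WB^q=W$ for some $q\ge1$.

Choose $\xi\in W$ outside the countably many proper subspaces of $W$ of the form $\{\zeta\in W:\zeta A_v=\zeta A_w\}$. Since $\xi\in Z(C_2)$,
$$\#\{A_w|_W:|w|\le k\}\le C_2k.\tag{6}$$
For a fixed word $v$, the maps $(B^{qj}A_v)|_W$, $j\ge0$, are distinct. An equality $(B^{qj}A_v)|_W=(B^{qj'}A_w)|_W$ implies $A_vA_w^{-1}\in G_0$. So distinct cosets $G_0A_v$ contribute disjoint families to (6), each of size at least $(k-|v|)/(q\ell)$.

There are thus at most $C_2q\ell$ cosets of the form $G_0A_v$. Each $A_i$ maps this finite set of cosets injectively into itself, hence onto itself. The set is therefore all of $G_0\backslash G$. ∎

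## 5. Construction of a Pisot factor

We need a form of Pisot's theorem [Pi], and include the classical argument. Write $\|\cdot\|_{\mathbb Z}$ for the distance to $\mathbb Z$, and $(\sigma y)_j=y_{j+1}$ for the shift on sequences.

**Lemma 12.** *Let $(u_j)_{j\in\mathbb Z}$ be a real linear recurrence sequence whose characteristic roots all have modulus greater than one. Suppose $\sum_{j\ge0}\|u_j\|_{\mathbb Z}^2<\infty$. Then there are a monic $H\in\mathbb Z[z]$, with no root of modulus $0$ or $1$, and a sequence $N\in\mathbb Q^{\mathbb Z}$ with $H(\sigma)N=0$, such that $u$ is the component of $N$ belonging to the roots outside the unit circle.*

*Proof.* Write the recurrence as $\sum_{l=0}^kc_lu_{j-l}=0$, with $c_0=1$. For $j\ge0$ let $N_j$ be a nearest integer to $u_j$. The sequence $y_j=\sum_lc_lN_{j-l}$, $j\ge k$, is square summable.

Consider $D_n=\det(N_{i+j})_{0\le i,j\le n}$. Column operations replace each column $j\ge k$ by $(y_{i+j})_i$, whose norm is at most $\epsilon_j=(\sum_{l\ge j}y_l^2)^{1/2}$. The first $k$ columns have norm at most $C^n$. Since $\epsilon_j\to0$, Hadamard's inequality gives
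$$|D_n|\le C^{kn}\prod_{j=k}^n\epsilon_j\to0.$$
So the integers $D_n$ vanish for large $n$.

By Kronecker's criterion, this implies that $\sum_j N_jz^j$ is a rational function. By Fatou's lemma on rational series with integer coefficients, its reduced denominator can be taken in $\mathbb Z[z]$ with constant term $1$. Both facts are proved in [Sal, Chapter I]. Let $H$ be the reciprocal polynomial of that denominator. For large $j$,
$$N_j=\sum_{H(\alpha)=0}Q_\alpha(j)\alpha^j,$$
where each $Q_\alpha$ is a nonzero polynomial of degree less than the multiplicity of $\alpha$.

Redefine $N_j$ by this formula for all $j\in\mathbb Z$. Running the recurrence backwards shows that all values are rational. The exponential polynomial $N_j-u_j$ tends to zero as $j\to+\infty$, so it involves only bases of modulus less than one. Since $u$ involves only bases of modulus greater than one, the lemma follows. ∎

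**Proposition 13.** *There is a Pisot factor $\pi$ with $\delta(\pi\mu)=\delta$.*

*Proof.* Replace $w_0$ by its $q$th power, so that Proposition 11 holds with $q=1$. Let $\mathcal S=G_0\backslash G$, with base point $o=G_0$ and representatives $g_s$, where $g_o=I$. Each letter acts by a permutation $s\mapsto si$ of the finite set $\mathcal S$, so words act transitively. There are integers $n(s,i)$ with
$$\xi g_sA_i=\xi B^{n(s,i)}g_{si}\qquad(\xi\in W).\tag{7}$$
Fix words $u_s,v_s$ with $ou_s=s$ and $sv_s=o$, taking $u_o$ empty. By (7), there are integers $e_s$ with $\xi g_sA_{v_s}=\xi B^{e_s}$ for $\xi\in W$.

**Step 1. There is $\eta\in W$ such that $\eta_j=\eta B^{-j}$ is extremal as $j\to+\infty$.**

Take an extremal sequence in $W$. Write its terms as $\xi_n=\eta^{(n)}B^{-j_n}$, with $\kappa^{|w_0|}\le|\eta^{(n)}|\le1$. We may assume that $\eta^{(n)}\to\eta\ne0$.

Fix $T>0$. By Lemma 8(a) and (7), for large $n$ there is a point $\eta^{(n)}B^{-j}g_s$ in the annulus $\{\kappa T\le|\zeta|\le T\}$ at which $|\varphi|\ge|\varphi(\xi_n)|$. The pair $(j,s)$ ranges over a finite set independent of $n$. Passing to the limit, we find a point $\eta_jg_s$ in this annulus with $|\varphi(\eta_jg_s)|\ge\delta$.

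Apply this with $T=K|\eta_k|$, for a constant $K$ and $k=1,2,\dots$. We get an extremal sequence $\zeta_k=\eta_{j(k)}g_{s(k)}$. The ratios $|\eta_{j+1}|/|\eta_j|$ lie in a compact subset of $(1,\infty)$. So for $K$ large enough, $j(k)-k$ is bounded above and is at least $\max_se_s$. Therefore
$$\eta_k=\zeta_kA_{v_{s(k)}}B^{\,j(k)-k-e_{s(k)}}$$
is the image of $\zeta_k$ under a word of bounded length. By Lemma 8(b), $(\eta_k)$ is extremal.

**Step 2. If $A_w\in G_0$, then $\sum_{j\ge0}\|\eta_jb_w\|_{\mathbb Z}^2<\infty$.**

Put
$$D(\xi)=\sum_ip_i|e(\xi b_i)\varphi(\xi A_i)-\varphi(\xi)|^2=\sum_ip_i|\varphi(\xi A_i)|^2-|\varphi(\xi)|^2,$$
and $F_s(j)=|\varphi(\eta_jg_s)|^2\in[0,1]$. Since each letter permutes $\mathcal S$, (7) gives
$$\sum_sD(\eta_jg_s)=\sum_ip_i\sum_s\bigl[F_{si}(j-n(s,i))-F_{si}(j)\bigr].$$
The sum over any interval of $j$ telescopes, and is at most $\sum_{i,s}p_i|n(s,i)|$. Hence $\sum_{j,s}D(\eta_jg_s)<\infty$.

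Adding the one-letter differences along a fixed word $w$, we obtain
$$\bigl(e(\eta_jb_w)\varphi(\eta_jA_w)-\varphi(\eta_j)\bigr)_{j}\in\ell^2.\tag{8}$$
For $w=w_0$ this says that $(\varphi(\eta_{j-1})-\varphi(\eta_j))_j\in\ell^2$. If $A_w\in G_0$, then $\eta_jA_w=\eta_{j-n}$ for a fixed $n$. So (8) gives $\bigl((e(\eta_jb_w)-1)\varphi(\eta_j)\bigr)_j\in\ell^2$. Since $|\varphi(\eta_j)|\to\delta>0$, Step 2 follows.

**Step 3. The factor.**

Let $\Gamma_0=\{\gamma\in\Gamma:\dot\gamma\in G_0\}$, a subgroup of finite index. Its Schreier generators are
$$f_{u_s}f_if_{u_{si}}^{-1}=f_{u_s\,i\,v_{si}}\,\bigl(f_{u_{si}v_{si}}\bigr)^{-1}.$$
Thus $\Gamma_0$ is generated by finitely many maps $f_w$ with $A_w\in G_0$.

Define a nonzero linear map $\pi:\mathbb R^d\to\mathbb R^{\mathbb Z}$ by $\pi(x)=(\eta_jx)_{j\in\mathbb Z}$. If $\gamma\in\Gamma_0$ and $\dot\gamma|_W=B^{n(\gamma)}|_W$, then
$$\pi(\gamma x)=\sigma^{-n(\gamma)}\pi(x)+\pi(\gamma0).\tag{9}$$
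For each generator $f_w$, the sequence $\pi(b_w)$ satisfies the recurrence given by the characteristic polynomial of $B^{-1}$. By Step 2, Lemma 12 applies to it. Let $H$ be the product of the resulting polynomials.

Identify the real sequences annihilated by $H(\sigma)$ with $\mathbb R^r$, $r=\deg H$, through the coordinates $0,\dots,r-1$. Rational sequences correspond to $\mathbb Q^r$. The shift becomes the companion matrix $M$ of $H$, and Lemma 12 says that $\pi(b_w)\in P_+\mathbb Q^r$ for each generator.

The group $P_+\mathbb Q^r$ is invariant under $M^{\pm1}$. So (9) gives $\pi(\gamma0)\in P_+\mathbb Q^r$ for all $\gamma\in\Gamma_0$. The subspace $\pi^{-1}(E^+)$ is then $\Gamma_0$-invariant, and equals $\mathbb R^d$ by Lemma 5(a). In particular $r\ge1$, the matrix $M$ is hyperbolic, and $\pi$ satisfies (P).

By Lemma 6, $\pi$ is a Pisot factor onto its image. Each $\eta_j$ belongs to $W(\pi)$, so $\delta(\pi\mu)=\delta$ by (3) and Step 1. ∎

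Lemma 7, Proposition 13 and (3) prove the first assertion and part (a) of Theorem 1. The case $\delta(\mu)=0$ of (a) is immediate from (3).

## 6. Rajchman Pisot factors are absolutely continuous

Let $\pi$ be any Pisot factor, with matrix $M$ and subgroup $\Gamma_0$. Now let $\mathcal S=\Gamma_0\backslash\Gamma$, with base point $o$ and representatives $\gamma_s$, where $\gamma_o=\mathrm{id}$. Put $\pi_s=\pi\circ\gamma_s$; in this section and the next, subscripts on $\pi$ denote cosets. By (P),
$$\pi_s\circ f_i=M^{-n(s,i)}\pi_{si}+P_+t(s,i),\qquad n(s,i)\in\mathbb Z.\tag{10}$$
After multiplying $\pi$ by a positive integer, we may assume that all $t(s,i)\in\mathbb Z^r$.

Given $s_0\in\mathcal S$, define
$$s_{k+1}=s_k\omega_{k+1},\qquad S_k=\sum_{l<k}n(s_l,\omega_{l+1}),\qquad t_k=t(s_k,\omega_{k+1}).$$
Almost surely $M^{-S_k}\dot\pi_{s_k}=\dot\pi_{s_0}A_{\omega|k}\to0$, and so $S_k\to+\infty$. The chain $(s_k,S_k)$ is therefore transient. By translation invariance and finiteness of $\mathcal S$, the expected number of visits of $S_k$ to an integer is bounded uniformly in that integer.

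For an integer $N\ge0$, put
$$\tau_N=\min\{k\ge0:S_k\ge N\},\qquad a_N=(s_{\tau_N},S_{\tau_N}-N),\qquad z_N=\sum_{l<\tau_N}M^{N-S_l}t_l.$$
The terminal mark $a_N$ ranges over a finite set $\mathcal A$. All exponents in $z_N$ are positive, so $z_N\in\mathbb Z^r$. Iterating (10) gives
$$M^N\pi_{s_0}(X)=P_+z_N+Y_N.\tag{11}$$
Here, by the strong Markov property, the law of $Y_N$ given $a_N=(s,j)$ is $M^{-j}\pi_s\mu$. The bound on visits gives
$$\sup_N\mathbb E|P_-z_N|\le C\sum_{j\ge1}\|M^jP_-\|<\infty.\tag{12}$$

Suppose that the $A_i$ are contractions in a common norm. Then $S_k\to\infty$ uniformly in $\omega$ and $s_0$. So there is $L$ with
$$S_{k+L}\ge S_k+1\quad\text{for all }k\text{ and all paths}.\tag{13}$$
Each integer is then visited at most $L$ times, and $\mu$ has compact support. In this case $P_-z_N$ and $Y_N$ are uniformly bounded.

**Proposition 14.** *If $\pi\mu$ is Rajchman, then every $\pi_s\mu$ is absolutely continuous. In the contracting case the densities are bounded.*

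*Proof.* First note that if $sw=s'$, then
$$\pi_s\mu\ge p_w(\pi_s\circ f_w)\mu,\tag{14}$$
and by (10) the measure $(\pi_s\circ f_w)\mu$ is an invertible affine image of $\pi_{s'}\mu$. Words act transitively on $\mathcal S$, so it suffices to prove the conclusion for one $s$.

Take $s_0=o$, and let $\lambda_N$ be the law of
$$M^N\pi(X)-z_N=Y_N-P_-z_N.$$
By (11) and (12), these laws are tight. Let $\lambda$ be a limit point.

A nonzero integer row vector $y$ cannot vanish on $E^+$, since otherwise the nonzero integer vectors $yM^N$ would tend to zero. So the restrictions of $yM^N$ to $E^+$ tend to infinity. As $yz_N\in\mathbb Z$,
$$\widehat\lambda_N(y)=\mathbb E\,e\bigl(yM^N\pi(X)\bigr)\to0.$$
Thus $\lambda$ projects to Haar measure on $\mathbb R^r/\mathbb Z^r$. It follows that $\lambda$ is at most Lebesgue measure on $\mathbb R^r$. Hence $P_+\lambda$ is absolutely continuous on $E^+$. In the contracting case $\lambda$ has compact support, so the density of $P_+\lambda$ is bounded.

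Each $P_+\lambda_N$ is a convex combination of the finitely many measures $M^{-j}\pi_s\mu$, $(s,j)\in\mathcal A$. The same is therefore true of $P_+\lambda$. Any term with positive weight gives the required $s$. ∎

**Proof of Theorem 1(b).** If $\mu$ is Rajchman, then so is its image in each Pisot factor, by (3). These images are absolutely continuous by Proposition 14. The converse follows from part (a) and the Riemann–Lebesgue lemma. ∎

## 7. The finite criterion

Assume that the $A_i$ are contractions in a common norm, and keep the notation of Section 6. Put $\Delta=|\det(M|_{E^+})|$, an algebraic number greater than one.

**The chain of marks.** The pair $(a_N,z_N)$ is a Markov chain with $z_{N+1}=Mz_N+u_{N+1}$. The next mark and the digit $u_{N+1}\in\mathbb Z^r$ are generated as follows.

* From a mark $(s,j)$ with $j\ge1$, move to $(s,j-1)$ with digit $0$.
* From a mark $(s,0)$, run a fresh path from $s$ until the first $k$ with $S_k\ge1$. Move to $(s_k,S_k-1)$ with digit $\sum_{l<k}M^{1-S_l}t_l$.

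By (13), $k\le L$ in the second case. So there are finitely many digits, and the transition probabilities are polynomials in $p$ with nonnegative integer coefficients. The set of possible transitions does not depend on $p$.

Choose a recurrent mark of the form $a_*=(s_*,0)$, and start two independent copies of the chain at $(a_*,0)$. Then $(a_N,a_N',z_N-z_N')$ is a Markov chain started at $e_*=(a_*,a_*,0)$. Let $\mathcal C$ be the communicating class of $e_*$, and let $T(p)$ be the transition matrix restricted to $\mathcal C$.

The class $\mathcal C$ is finite. Indeed, let $(a,a',y)\in\mathcal C$, and let $D$ bound the norms of the differences of digits. Since this state can be reached from $e_*$,
$$|P_-y|\le D\sum_{j\ge0}\|M^jP_-\|.$$
Since $e_*$ can be reached from it,
$$|P_+y|\le D\sum_{j\ge1}\|M^{-j}P_+\|.$$
Only finitely many $y\in\mathbb Z^r$ satisfy both bounds. So $T(p)$ is obtained from the data (10) by a finite search.

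**Proposition 15.** *The measure $\pi\mu_p$ is absolutely continuous if and only if $\operatorname{spr}T(p)=1/\Delta$.*

*Proof.* By (14), we may replace $\pi\mu$ by $\nu=\pi_{s_*}\mu$. Constants below may depend on $p$ but not on $N$. Put
$$\rho=\operatorname{spr}T(p),\qquad\theta_N=T(p)^N(e_*,e_*),\qquad c_N=\mathbb P(z_N=z_N')=\sum_z\mathbb P(z_N=z)^2.$$
A path from $e_*$ to itself stays in $\mathcal C$, so $\theta_N$ is the probability of being at $e_*$ at time $N$. The matrix $T(p)$ is nonnegative and irreducible. By Perron–Frobenius theory, $\theta_N\le\rho^N$ and $\limsup\theta_N^{1/N}=\rho$.

The Cauchy–Schwarz inequality gives
$$c_N\le|\mathcal A|\sum_a\mathbb P(a_N=a_N'=a,\ z_N=z_N').$$
From each mark $a$ reachable from $a_*$, fix a sequence of transitions back to $a_*$, of length $l_a$. Both copies follow it with positive probability. So the term indexed by $a$ is at most $C\theta_{N+l_a}$. We conclude that
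$$\theta_N\le c_N\le C\rho^N.\tag{15}$$

By (11) and the boundedness of $Y_N$ and $P_-z_N$, the unit cubes centered at the values of $z_N$ lie in $M^NK^++K^-$, for fixed balls $K^\pm\subset E^\pm$. Comparing volumes, $z_N$ takes $O(\Delta^N)$ values. Hence $c_N\ge c\Delta^{-N}$ for some $c>0$, and (15) gives $\rho\ge1/\Delta$.

Suppose that $\nu$ is absolutely continuous. Then so is $\pi\mu$, which is therefore Rajchman. By Proposition 14, $\nu$ has a bounded density. By (11), the event $z_N=z$ confines $\pi_{s_*}(X)$ to a set of volume $O(\Delta^{-N})$. Hence $c_N\le\max_z\mathbb P(z_N=z)\le C\Delta^{-N}$, and (15) gives $\rho\le1/\Delta$.

Conversely, suppose that $\rho=1/\Delta$. Let $V$ be independent of the path and uniform on the unit ball of $E^+$. By (11), the variables $M^{-N}(P_+z_N+V)$ converge in law to $\nu$.

Since $z_N$ is an integer vector and $P_-z_N$ is bounded, the unit balls centered at the points $P_+z$, for the possible values $z$ of $z_N$, have uniformly bounded overlap. The density of $M^{-N}(P_+z_N+V)$ therefore has squared $L^2$ norm at most $C\Delta^Nc_N$. This is bounded, by (15). Weak compactness shows that $\nu$ has a density in $L^2$. ∎

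**Proof of Theorem 2.** Apply Proposition 15 to each of the $h$ factors in Theorem 1. This gives the criterion, which is a semialgebraic condition on $p$.

If $h\ge1$, every Rajchman weight satisfies the polynomial equation
$$\det\bigl(I-\Delta_1T_1(p)\bigr)=0.$$
Evaluate the polynomial entries of $T_1$ at the vertex $p=(1,0,\dots,0)$. All transitions become deterministic, so we get a zero-one matrix with at most one nonzero entry in each row. Its eigenvalues are zero or roots of unity. Since $\Delta_1>1$, the determinant is nonzero at this vertex.

Thus substituting $p_m=1-p_1-\dots-p_{m-1}$ gives a nonzero polynomial with algebraic coefficients. The remaining assertions follow. ∎

## 8. The corollaries and an example

**Proof of Corollary 3.** The direction of an invariant affine subspace is $G$-invariant, so $\Phi$ is affinely irreducible. Suppose that $\mu$ is not Rajchman. By Theorem 1 there is a Pisot factor $\pi$, and a finite-index subgroup of $G$ acts on $W(\pi)\ne0$ through a cyclic group.

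Let $G_1$ be the normal core of this subgroup. It has finite index, and it acts commutatively on each space $W(\pi)g$, $g\in G$. These spaces span all row vectors, by irreducibility. So $G_1$ is abelian, a contradiction.

For the last assertion, an abelian group of real matrices has an invariant subspace of dimension one or two. If the group has finite index in $G$, this subspace has a finite $G$-orbit. That is impossible when $G$ is strongly irreducible and $d\ge3$. ∎

**Proof of Corollary 4.** Let $\pi$ be a Pisot factor. Choose $q\ge1$ with all $f_i^q\in\Gamma_0$, and put $n_i=n(f_i^q)$. On $W(\pi)$ we have $A_i^{qn_j}=A_j^{qn_i}$. If some vector in $W(\pi)$ has a nonzero $k$th coordinate, it follows that
$$n_j\log|a_{i,k}|=n_i\log|a_{j,k}|\quad\text{for all }i,j.$$
The $n_i$ are not all zero. Otherwise each $A_i^q$ would act trivially on $W(\pi)$, so that $\chi_k=0$, contrary to contraction on average. Thus $\chi_k$ is a nonzero multiple of $(n_i)_i$.

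So $W(\pi)$ is supported on one block $J$, and $\delta(\pi\mu)\le\delta(\mu_J)\le\delta(\mu)$. Now apply Theorem 1(a). ∎

**Example: the finite-index subgroup is needed.** Let
$$f_1(x,y)=(x/3,\ y/9),\qquad f_2(x,y)=(y/3+1,\ x/3).$$
These maps have no common fixed point, and $G$ is irreducible and proximal. The elements of $\Gamma$ with diagonal linear part form a subgroup of index two. For this subgroup, $\pi(x,y)=x$ is a Pisot factor with $M=(3)$.

The image of the attractor under $\pi$ is covered by $2^n$ intervals of length $O(3^{-n})$, so it has measure zero. By Theorem 1, no $\mu_p$ is Rajchman.

However, no Pisot factor has $\Gamma_0=\Gamma$. By irreducibility such a factor would be injective, and then $A_1$ and $A_2$ would commute. So the obstruction here is not visible in any self-similar or homogeneous quotient of the system.
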